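\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{propos}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\RR{\mathbb{R}}
\def\HH{\mathbb{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\tO}{\widetilde O}
\newcommand{\BMO}{\mathrm{BMO}}
\newcommand{\VMO}{\mathrm{VMO}}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Nonuniqueness with initial vorticity in VMO]
{Nonuniqueness for the Euler equations in the half-plane with initial vorticity in VMO}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bounded mean oscillation is the natural substitute for boundedness in Yudovich's uniqueness theorem. We show that, in the half-plane, the theorem does not extend to initial data in this class. We construct a compactly supported vorticity of vanishing mean oscillation, bounded by an arbitrarily small power of a logarithm, from which the unforced Euler equations have two renormalized, energy conserving solutions.
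\end{abstract}

\maketitle

\section{Introduction}

We study the Euler equations in the half-plane $\HH=\{x_2>0\}$, in vorticity form
\begin{equation}\label{eq:EU}
\begin{cases}
\partial_t\omega+u\cdot\nabla\omega=0,\\
u=\nabla^\perp\psi=(-\partial_2\psi,\partial_1\psi),\qquad -\Delta\psi=\omega,\qquad \psi|_{\partial\HH}=0 .
\end{cases}
\end{equation}
Yudovich proved uniqueness for bounded vorticity \cite{Yud63}, and later for vorticities whose $L^p$ norms grow about as slowly as $\log p$ \cite{Yud95}. Following Bru\'e and Colombo \cite{BC}, one may ask which other spaces can replace $L^\infty$.

The first candidate is $\BMO$. It scales like $L^\infty$, and the $L^p$ norms of its elements grow at most linearly in $p$, which is the growth that Yudovich's argument requires of $\nabla u$. In the plane, two solutions whose vorticities \emph{remain} in $\BMO$ coincide \cite{Vis99,AB}. However, $\BMO$ is not invariant under rearrangements. Well-posedness is known in smaller spaces \cite{BK}, and strong ill-posedness in $\BMO$ was recently obtained in \cite{SK}. These results leave open whether an \emph{initial} vorticity in $\BMO$ determines the evolution.

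We prove that in the half-plane it does not, even if the mean oscillation vanishes. Here $\|\omega\|_{\BMO}$ is the supremum of the mean oscillation of $\omega$ over squares contained in $\HH$, and $\VMO(\HH)$ is the closure of $C_c^\infty(\overline\HH)$ in this seminorm.

\begin{theorem}\label{thm:main}
For every $\beta>0$ there exist a compactly supported $\omega_0$ and two solutions $\omega^{\rm e},\omega^{\rm o}\in\bigcap_{1\le p<\infty}C^0([0,\infty);L^p(\HH))$ of \eqref{eq:EU} with initial datum $\omega_0$, such that
\begin{itemize}
\item[(i)] $\omega_0\in\VMO(\HH)\cap C^\infty(\overline\HH\setminus\{0\})$ and $|\omega_0(x)|\le C(1+|\log|x||)^\beta$;
\item[(ii)] both solutions are strong limits of smooth solutions, are renormalized, and conserve the kinetic energy and the distribution function of the vorticity;
\item[(iii)] $\omega^{\rm e}(t)\ne\omega^{\rm o}(t)$ along a sequence of times $t\to0$.
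\end{itemize}
\end{theorem}

Nonuniqueness with control on the vorticity was obtained by convex integration in the Lorentz space $L^{1,\infty}$ \cite{BC}, and then in $L^p$ for $p$ close to $1$ \cite{BCK}. Vishik \cite{Vis18} treated every finite $p$ with the help of a force. Very recently the force was removed by Choi \cite{Choi}, Coiculescu \cite{Coi}, and Hou, Qin, Song and Zhang \cite{HQSZ1,HQSZ2}, by means of infinite cascades of unstable vortices. To our knowledge, the slowest growth of $\Theta(p)=\|\omega_0\|_{L^p}$ reached in this way is that of \cite{HQSZ2}, where $\int^\infty dp/\Theta(p)<\infty$. The same paper proves uniqueness for its vortex arrays when the integral diverges. By the John--Nirenberg inequality it diverges for every datum in $\BMO$, so a different mechanism is needed. In Theorem~\ref{thm:main} we have $\Theta(p)\le Cp^\beta$.

A separate line of work constructs admissible weak solutions from data with $L^p$ vorticity \cite{Men}, and from data just beyond Yudovich's condition \cite{Conv}. There the vorticity is not controlled at positive times.

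\subsection{Strategy of proof}
As in \cite{Choi,Coi,HQSZ1,HQSZ2}, one bit of information travels from infinitely small scales to a fixed scale in finite time. An unstable vortex of amplitude $M$ moves it across about $M$ dyadic scales per unit time. At scale $e^{-L}$ a function in $\BMO$ has amplitude $M\lesssim L$, which is too slow. We use instead the logarithmic loss in the Biot--Savart law: vorticity of amplitude $M$ spread over $L$ scales creates a strain of size $ML$, as in \cite{BaCh,KS}. With $M=L^\beta$ this is fast enough. A strain alone does not move vorticity to larger scales, so we combine two kinds of objects.

The \emph{pumps} are thin layers of large vorticity along the boundary, and this shape keeps their mean oscillation small. At a prescribed time the $n$-th pump strongly compresses a small neighbourhood of the origin in the horizontal direction, and then stretches it back.

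The \emph{gates} are weak wave packets with almost horizontal crests. During the stroke of its pump, a gate passes through a resonance. Its quadratic self-interaction then leaves behind a low frequency vorticity, which we call the signal. The far field of the signal slightly tilts the crests of the next, larger gate, and this is enough to destroy the next resonance. Hence a gate emits a signal if and only if the previous one does not. Truncating the sequence of gates at an even or an odd index gives the two solutions.

The main difficulty is that the pumps tilt the gates much more than the signals do. We compensate for this exactly, by defining each gate as a pull-back under a reference flow. This works because the pumps are stable in logarithmic coordinates, with a loss $e^{o(L)}$. Yudovich's estimate would lose $e^{CL}$ with a large $C$.

Several ideas are borrowed. Lemma~\ref{lem:smooth}(ii) is a version of the key lemma of Kiselev and \v Sver\'ak \cite{KS}. The use of short waves in a strain goes back to Kelvin and Orr; see \cite{FV,LH,BL}. The creation of low frequencies by quadratic interaction is the basic step of convex integration, as in \cite{BC}. Two solutions distinguished by the parity of a cascade appear in \cite{CP}.

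\begin{remark}
By odd reflection we obtain two solutions in $\RR^2$ with the same datum and $\|\omega(t)\|_{L^p}\le Cp^\beta$. The reflected datum is not in $\BMO(\RR^2)$. The boundary is essential for the $\VMO$ bound, and we do not settle the problem for $\BMO$ data in the whole plane.
\end{remark}

\section{Iteration and truncated solutions}

All our vorticities are odd in $x_1$, so we regard them as functions on $\Omega=(0,\infty)^2$. We may assume $\beta\le1/10$. Given pumps $g_n$ and gates $f_n$, $n\ge n_0$, let $\omega^J$ be the smooth solution of \eqref{eq:EU} with datum
\[
\omega_0^J=\sum_{n=n_0}^{2J}g_n+\sum_{n=n_0}^{J}f_n .
\]

\begin{propos}\label{prop:iter}
There exist $n_0$, functions $g_n,f_n,\ell_n\in C_c^\infty(\Omega\cap B_1)$, times $t_n^+\downarrow0$ and numbers $0<10\eps_n\le\eps_n'$ with the following properties.
\begin{itemize}
\item[(i)] The series $\omega_0=\sum_{n\ge n_0}(g_n+f_n)$ converges in every $L^p$, $p<\infty$, and satisfies Theorem~\ref{thm:main}(i).
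\item[(ii)] For every $J\ge n_0$ there are numbers $z_{n_0},\dots,z_J$ and $z_{J+1}=0$ such that, for $n_0\le n\le J$,
\begin{gather}
\tfrac12|z_n|\le\Big|\int_\Omega\omega^J(t_n^+)\,\ell_n\Big|\le2|z_n|,\label{eq:test}\\
|z_{n+1}|\le\eps_{n+1}\ \Rightarrow\ |z_n|\ge\eps_n',\qquad\quad
|z_{n+1}|\ge\eps_{n+1}'\ \Rightarrow\ |z_n|\le\eps_n .\label{eq:not}
\end{gather}
\end{itemize}
\end{propos}

\begin{proof}[Proof of Theorem \ref{thm:main} given Proposition \ref{prop:iter}]
Extend $\omega^J$ oddly to $\RR^2$. These functions are bounded in $L^\infty(L^1\cap L^p)$ for every $p<\infty$. Hence the velocities are uniformly bounded and locally equicontinuous in space and time. On bounded time intervals the supports stay in a fixed compact set.

Take one subsequence of even $J$ and one of odd $J$ along which the velocities converge locally uniformly. By the DiPerna--Lions stability theorem \cite[Theorem II.4]{DL}, along each of them $\omega^J$ converges in $C^0_{\rm loc}(L^p)$ to a renormalized solution with datum $\omega_0$. Call the limits $\omega^{\rm e}$ and $\omega^{\rm o}$. The energy $\frac12\int\psi\omega$ and the distribution function pass to the limit.

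By \eqref{eq:not}, $|z_n|\ge\eps_n'$ if $J-n$ is even and $|z_n|\le\eps_n$ if $J-n$ is odd. Thus $|\int\omega(t_n^+)\ell_n|$ is at least $5\eps_n$ for one limit and at most $2\eps_n$ for the other.
\end{proof}

It remains to prove Proposition~\ref{prop:iter}. We build the pumps in Section~\ref{sec:blocks} and the gates in Section~\ref{sec:pert}. In Section~\ref{sec:signal} we compute $z_n$ in terms of $z_{n+1}$.

\section{Preliminary lemmas}

\subsection{Logarithmic coordinates}
For $x\in\Omega$ we set from now on
\[
a=-\log x_1,\quad b=-\log x_2,\quad p=\frac{a+b}2,\quad q=\frac{b-a}2,\quad c=\min(a,b)=p-|q| .
\]
Thus $x_1x_2=e^{-2p}$ and $|x|\sim e^{-c}$, and $q$ is large and positive near the horizontal axis. Distances in the $(a,b)$ plane are called log-distances. We write $Z$ for either of the derivatives $x_1\partial_1$, $x_2\partial_2$, and $\|\omega\|_k=\sum_{i\le k}\|Z^i\omega\|_{L^\infty}$.

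Let $\psi[\omega]=x_1x_2\,\varphi[\omega]$ be the Dirichlet stream function in $\Omega$, and let $u[\omega]$ be its velocity. In the coordinates $(a,b)$ this velocity is $V[\omega]=(-u_1/x_1,-u_2/x_2)$. A pure strain $\psi=sx_1x_2$ has $V=(s,-s)$, that is, $\dot p=0$ and $\dot q=-s$. We define
\begin{equation}\label{eq:s}
s[\omega](c)=\frac2\pi\iint_{\{p'\le c\}}\frac{\omega}{\cosh^2(2q')}\,dp'\,dq' ,
\end{equation}
and note that $\int_\RR\cosh^{-2}(2q)\,dq=1$. The letter $C$ denotes absolute constants.

\subsection{Smooth vorticities}
\begin{lemma}\label{lem:smooth}
Let $\omega$ be supported in $\Omega\cap B_1$ and let $x\in\Omega\cap B_1$. At the point $x$:
\begin{itemize}
\item[(i)] $|V[\omega]|\le C(1+p)\|\omega\|_0$ and $|Z^2V[\omega]|\le C(1+p)\|\omega\|_2$;
\item[(ii)] $|V[\omega]-(s,-s)|\le C\|\omega\|_1$, where $s=s[\omega](c)$;
\item[(iii)] if $\|Z\omega\|_0\le1$, then $|ZV[\omega]|\le C(1+\|\omega\|_0)+C\|Z\omega\|_0\log(2+\|\omega\|_2)$.
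\end{itemize}
\end{lemma}

\begin{proof}
By symmetry it suffices to treat $V_1$. Let $T_r$ be the Dirichlet heat semigroup of the half-line at time $r^2$, and set $A_r=\frac rxT_r$ and $B_r=r\partial_xT_r$. Then
\[
V_1=2\int_0^\infty(A_r\otimes B_r)\omega\,\frac{dr}r .
\]

Let $r\ge|x|$. The kernel of $A_r\otimes B_r$ is a smooth function of $x/r$ with values in $L^1$, and it is even in each component. The integrand is bounded by $C\min(1,r^{-4})\|\omega\|_0$. Its $Z$-derivatives, and its difference from its value at $x=0$, are bounded by $C|x|^2r^{-2}\|\omega\|_0$. The values at $x=0$ integrate over $r\ge|x|$ to
\[
\frac4\pi\int_\Omega\vartheta\Big(\frac{|x'|}{|x|}\Big)\frac{x_1'x_2'}{|x'|^4}\,\omega(x')\,dx',\qquad\vartheta(\tau)=\int_0^{\tau^2/4}ve^{-v}\,dv .
\]
This is \eqref{eq:s} with $\one_{\{p'\le c\}}$ replaced by $\vartheta$. The two expressions differ by at most $C\|\omega\|_0\int(1+|q'|)\cosh^{-2}(2q')\,dq'$.

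Now let $r\le|x|$. The Gaussian form of the kernels gives, for functions of one variable,
\[
|A_rf(x)|\le C\min\Big(1,\frac rx\Big)\|f\|_0,\qquad|B_rf(x)|\le C\min\Big(\|f\|_0,\frac rx\|f\|_1\Big).
\]
The same bounds hold for $(r\partial_r)^iA_r$ and $(r\partial_r)^iB_r$, $i\le2$. By scaling, $ZA_r=A_rZ-r\partial_rA_r$, and likewise for $B_r$.

If $x_1\ge x_2$, the factor $r/x_1$ shows that this range contributes at most $C\|\omega\|_k$ to $Z^kV_1$. If $x_2\ge x_1$, we obtain (i) from $\int_0^{|x|}\min(1,r/x_1)\frac{dr}r\le C(1+p)$, and (ii) from the factor $r/x_2$. For (iii), the terms in which $Z$ falls on a kernel are handled as in (ii). The remaining term is bounded by $C\int_0^{|x|}\min(\|Z\omega\|_0,\frac r{x_2}\|\omega\|_2)\frac{dr}r$.
\end{proof}

\subsection{Thin and distant vorticities}
\begin{lemma}\label{lem:thin}
Let $|\omega|\le1$ have bounded support.
\begin{itemize}
\item[(i)] If $\omega$ is supported in $\{x_1\le X\}$ or in $\{x_2\le X\}$, then $|u[\omega]|\le CX$.
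\item[(ii)] If $\omega$ is supported in $\{x_1x_2\le A\}$, then $|x||u[\omega]|\le CA$, and hence $|V[\omega]|\le CAe^{2p}$.
\end{itemize}
\end{lemma}

\begin{proof}
The gradient of the Green function of $\HH$ is at most $C\min(|x-x'|^{-1},x_2'|x-x'|^{-2})$. Integrating over a strip gives (i).

For (ii) use the complex variable $\zeta=x^2\in\HH$. Then $|x||u|=2|\zeta||\nabla_\zeta\psi|$, and $-\Delta_\zeta\psi=\omega/(4|\zeta|)$ is supported in a strip of height $2A$. By (i), the sources with $|\zeta'|\ge|\zeta|/2$ contribute at most $CA/|\zeta|$ to $\nabla_\zeta\psi$. The others contribute at most $C|\zeta|^{-2}$ times their area, which is again at most $CA/|\zeta|$.
\end{proof}

We call two sets \emph{separated} if $|x-x'|\ge(|x|+|x'|)/100$ for all $x$ in one and $x'$ in the other. We write $[\varphi]=\sum_{k=1}^5|x|^k|\nabla^k\varphi|$. This quantity measures the deviation of the velocity from a pure strain.

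\begin{lemma}\label{lem:far}
If $x$ is separated from $\supp\omega$, then $\varphi=\varphi[\omega]$ satisfies
\[
|\varphi(x)|\le C\int\frac{x_1'x_2'\,|\omega|}{(|x|+|x'|)^4}\,dx',\qquad
[\varphi](x)\le C\int\frac{|x|^2\,x_1'x_2'\,|\omega|}{(|x|+|x'|)^6}\,dx' .
\]
\end{lemma}

\begin{proof}
In complex notation the Green function of $\Omega$ is
\begin{equation}\label{eq:G}
G=\frac1{2\pi}\log\frac{|x^2-\bar x'^{\,2}|}{|x^2-x'^{\,2}|},\qquad\text{so that}\quad
G=-\frac1\pi\sum_{k\ge1}\frac1k\,{\rm Im}(x^{-2k})\,{\rm Im}(x'^{\,2k})\ \text{ if }|x'|<|x| .
\end{equation}
It is odd in each of the four real variables. On separated pairs, $G/(x_1x_2x_1'x_2')$ is therefore smooth, even in each variable, and homogeneous of degree $-4$. Both bounds follow.
\end{proof}

\section{Building blocks}\label{sec:blocks}

\subsection{General notation}
We fix a small absolute constant $\delta>0$, and then $n_0$ large depending on $\delta$ and $\beta$. The constants in $O(\cdot)$ may depend on $\delta$ and $\beta$. The symbol $o(1)$ denotes quantities that tend to zero as $n_0\to\infty$, uniformly in all indices. Set
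\begin{gather*}
L_n=(1+\delta)^n,\qquad Q_n=L_n/10,\qquad\Delta_n=\delta L_n=L_{n+1}-L_n,\qquad\lambda_n=\delta^3L_n,\\
M_n=L_n^\beta,\qquad S_n=M_n\lambda_n,\qquad R_n=e^{\Delta_n},\qquad\alpha_n=R_n^{-1.2},\qquad N_n=R_n^{9.03}.
\end{gather*}
Define times $t_n<t_n^*<t_{n-1}$, with $t_n\to0$, by
\[
3S_n(t_n^*-t_n)=Q_n+6\Delta_n,\qquad S_n(t_{n-1}-t_n^*)=Q_{n-1}+6\Delta_n .
\]
Then $M_nt_n$ does not depend on $n$. We call $[t_n,t_{n-1}]$ \emph{stage $n$}; stages with larger index come first. Let $q_*(t)$ be the piecewise linear function with $q_*(t_n)=Q_n$ and $q_*(t_n^*)=-6\Delta_n$. Let $t_n^-<t_n^+$ be the two times in stage $n$ at which $q_*=Q_n/3$.

Let $\xi_n$ be the point with $a=L_{n+1}-\Delta_n/100$ and $q=Q_n$, and let $p_n$ be its $p$ coordinate. The gates will be smooth functions such that
\begin{equation}\label{eq:gate}
|f_n|\le\alpha_n,\qquad\supp f_n\text{ is within log-distance $1$ of }\xi_n .
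\end{equation}

Now fix $n$ and drop it from the notation, so that $L=L_n$, $t^\pm=t_n^\pm$, and so on. We write $A\lessapprox B$, or $A=\tO(B)$, if $|A|\le R^{C\delta}B$. This notation absorbs powers of $L$ and factors $e^{o(L)}$. Choose $P\in[100L,101L]$ at distance at least $10\Delta$ from all the numbers $L_m$ and $p_m$.

Assume that the \emph{outer gates} $f_m$, $m<n$, have been defined and satisfy \eqref{eq:gate}. The \emph{reference solution} $\bar\omega$ is the smooth solution with datum
\[
\sum_{L_m<P}g_m+\sum_{m<n}f_m .
\]
It does not depend on $J$. We use the words pump and gate also for the transported summands. Let $\bar g$ be the sum of the pumps in $\bar\omega$, and let $s=s[\bar g]$. All times are restricted to $[0,t_{n-1}]$, an interval of length $O(1/M)$.

\begin{propos}[Building blocks]\label{prop:pumps}
There are pumps $g_m$, supported in $\{|c-L_m|,|p-L_m|\le4\lambda_m\}$ and with $|g_m|\le CM_m$, such that every reference solution has the following properties.
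\begin{itemize}
\item[(i)] $\|Z\bar g\|_0\le1$, and $|V[\bar g]-(s,-s)|+|ZV[\bar g]|=O(M)$ in $\Omega\cap B_1$. The particles of the pumps change $p$ by $O(1)$.
\item[(ii)] Up to time $t_m$, the integral of $\sup\{|s(c)|:c\le L_{m+1}-4\lambda_{m+1}\}$ is $o(\lambda_m)$, and pump $m$ moves by a log-distance $o(\lambda_m)$. If $m<n$, gate $m$ also moves by $o(\lambda_m)$, and its log-diameter stays $O(1)$.
\item[(iii)] Let $k\ge n$ and $L_k<P$. Then
\[
\int_{t_k}^{t_{k-1}}\sup_{c\ge L_k+4\lambda_k}|s+\dot q_*|\,dt\le C\lambda_k .
\]
For these $c$ and for $t_k+C/M_k\le t\le t_k^*-1/M_k$ we have $s=3S_k(1+o(1))$.
\item[(iv)] In such a stage $k$, pump $k$ stays in $\{|c-L_k|\le4\lambda_k\}$. The pumps $m>k$ stay in $\{L_k-4\lambda_k\le c\le L_{k+1}+4\lambda_{k+1}\}$. They lie in $\{c\ge L_{k+1}-C\lambda_k\}$ until time $t_k+C/M_k$, and in $\{q\le-\lambda_k\}$ afterwards. From time $t_k+\Delta_k/S_k$ on, they lie in $\{c\le L_k+4\lambda_k\}$.
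\end{itemize}
\end{propos}

\subsection{Construction of the pumps}
For pump $k$ write $\hat a=(a-L_k)/\lambda_k$, and similarly $\hat b,\hat c,\hat p$. Set
\[
W_k=L_k^{2/3},\quad h_k=L_k^{-1/10},\quad s_k^0=\sum_{m=n_0}^kh_m\lambda_m,\quad d_k=s_k^0t_k,\quad a_*=e^{-M_k(t_k^*-t_k)} .
\]
The number $a_*$ does not depend on $k$. Moreover $W_k=o(d_k)$, $d_k=o(\lambda_k)$, $M_k=o(s_k^0)$ and $s_k^0=o(S_k)$. We let $g_k$ be the mollification at scale $W_k$, in the variables $(a,b)$, of
\begin{multline*}
\frac\pi2h_k\,\one_{\{-3<\hat p<-2,\ |q|<\lambda_k/2\}}\\
+\frac\pi2M_k\,\one_{\{\hat a>-1,\ q>d_k\}}\Big(\one_{\{0<\hat p<1\}}+4\cdot\one_{\{1<\hat p<2,\ \hat a>a_*\}}-2\cdot\one_{\{2<\hat p<3\}}\Big).
\end{multline*}
We call the first term the seed and the other three the bands. By \eqref{eq:s}, only vorticity near the diagonal $q=0$ creates strain. The seeds bring the bands to the diagonal at time $t_k$. The strain is then $(1+4-2)S_k$. It becomes $(1-2)S_k$ when the second band runs out.

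We prove Proposition~\ref{prop:pumps} by a continuity argument. Divide the pumps into groups: each pump $m<n$ is a group, and the pumps $m\ge n$ form one group, with index $n$. We assume that the groups and the outer gates are mutually separated. We also assume that the group $\bar g_{(m)}$ of index $m$ lies in $\{p\le200L_m\}$ and satisfies
\begin{equation}\label{eq:boot}
\|Z\bar g_{(m)}\|_0\le M_mL_m^{-0.6}.
\end{equation}
The next two subsections improve all these assumptions.

\subsection{Regularity of the pumps}
Let $D_m=\|Z^2\bar g_{(m)}\|_0$, and assume also that $\log(2+D_m)\le L_m^{1/2}$. Lemma~\ref{lem:smooth}(ii) and (iii), summed over the groups, give the bounds on $V[\bar g]$ in (i). By Lemma~\ref{lem:far}, the outer gates add $O(1)$ to $V$, $ZV$ and $Z^2V$ at points separated from them. Since the time is $O(1/M)$, we obtain $\|Z\bar g_{(m)}\|_0=O(M_m/W_m)$, which improves \eqref{eq:boot}.

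On the support of $\bar g_{(m)}$ we bound $Z^2V$ by Lemma~\ref{lem:smooth}(i) for the group itself, and by Lemma~\ref{lem:far} for everything else. This gives
\[
\dot D_m\le O(M)D_m+\big(O(M)+CL_m(M_m+D_m)\big)M_mL_m^{-0.6}.
\]
Hence $\log(2+D_m)=O(L_m^{0.4})$, which improves the assumption on $D_m$. All particles separated from the outer gates therefore obey
\begin{equation}\label{eq:ode}
\dot p=O(M),\qquad\dot q=-s(c)+O(M).
\end{equation}
The same holds for the particles of outer gate $m$, because its own contribution is at most $C\alpha_mL_m\le1$ by Lemma~\ref{lem:smooth}(i). This proves (i) and the bound on the log-diameters in (ii).

\subsection{Motion of the pumps}
Since $p$ is conserved up to $O(1)$, for $c\le L_{k+1}-4\lambda_{k+1}$ the strain $s(c)$ depends only on the pumps $m\le k$.

\emph{Waiting.} Suppose that the bands of each pump $m\le k$ lie in $\{q\ge W_m\}$ and that its seed has moved by $o(\lambda_m)$. Then $|s|\le s_k^0(1+o(1))$ in the above range of $c$, and $s=s_k^0(1+o(1))$ if in addition $\hat c\ge-3/2$. By \eqref{eq:ode}, the choice of $d_k$ and induction on $k$, this situation persists until time $t_k(1-o(1))$. Since always $|s|=O(S_k)$ in this range, (ii) follows. We also see that, up to an exceptional time $o(1/M_k)$, the pumps $m<k$ act during stage $k$ only through their seeds.

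\emph{Starting.} Let $k\ge n$. The first two bands are nonnegative, so $s\ge s_k^0(1-o(1))$ for $-3/2\le\hat c\le2-o(1)$. Consider a particle with $0<\hat p<2-o(1)$ that starts with $q\le d_k+W_k$. By \eqref{eq:ode}, it has $q\le-W_k$ from time $t_k(1+o(1))$ on. Particles that start with $\hat a\le-1/2$ feel only the seeds and move by $o(\lambda_k)$.

From that time on, the strip $|q|\le W_k$ is therefore filled, for $0<\hat p<2$, with particles coming from $\{\hat a>-1/2,\ q>d_k+W_k\}$. Here and below we ignore ranges of $\hat p$ of length $o(1)$. In particular $s=S_k(\hat c+o(1))$ for $0\le\hat c\le1$, throughout the stage.

The particles with $1<\hat p<2$ obey $\frac d{dt}\hat a=M_k(\hat a+o(1))$ while $0\le\hat a\le1$. Those starting at $\hat a=a_*$ reach $\hat a=1$ at time $t_k^*+o(1/M_k)$. So the second band contributes $4S_k(1+o(1))$ until then. After a further time $2/M_k$ it contributes $o(S_k)$.

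While the second band is active, $s\ge S_k(1-o(1))$ for $1\le\hat c\le4$, whatever the third band does. Hence the particles with $2<\hat p<3$ that start with $q\le d_k+W_k$ cross the diagonal by time $t_k+o(1/M_k)$. They reach $\hat b\le1$ by time $t_k+C/M_k$. They do not come back, because $s\ge S_k/3$ for $\frac12\le\hat c\le\frac32$. So the third band fills the strip $|q|\le W_k$ for the rest of the stage, and it contributes $-2S_k(1+o(1))$.

Since $s=o(S_k)$ for $\hat c\le0$, pump $k$ stays in $\{|\hat c|\le4\}$, and no deeper pump leaves $\{\hat c\ge-4\}$.

\emph{Removal of the deeper pumps.} We argue by downward induction on $k$; for the largest $k$ there is nothing to prove. At time $t_k$ the pumps $m>k$ lie in $\{|c-L_{k+1}|\le4\lambda_{k+1}\}$. Those with $m>k+1$ have $q\le-\Delta_k/2$ and do not contribute to $s$. Pump $k+1$ has $q\le C\lambda_k$, and it contributes at least $-2S_{k+1}(1+o(1))$.

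Once pump $k$ has started, we thus have $S_k/2\le s\le CS_k$ for all $\hat c\ge1$. After a time $C/M_k$ all the pumps $m>k$ lie in $\{q\le-\lambda_k\}$, and they have moved by at most $C\lambda_k$. From then on $s=3S_k(1+o(1))$ for $\hat c\ge4$, as long as the second band is active. They reach $\hat b\le1$ before time $t_k+\Delta_k/S_k$, and they do not come back. This proves (iii) and (iv).

Properties (i), (ii) and (iv) improve the remaining assumptions of the continuity argument. Proposition~\ref{prop:pumps} is proved.\qed

\subsection{Separation lemma}
We call the gates with $m\ge n$ and $p_m<P$ \emph{inner}. For such $m$, let $\bar\xi_m(t)$ be the reference trajectory from $\xi_m$. Let $K_m(t)$ be the log-ball of radius $3$ around it, and let $U_m(t)$ be the union over $x\in K_m(t)$ of the sets $\Omega\cap B_{|x|/10}(x)$.

\begin{lemma}\label{lem:sep}
The following hold.
\begin{itemize}
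\item[(i)] $\bar\xi_m$ has $p=p_m+O(1)$ and $|q-\min(Q_m,q_*)|\le C\delta\Delta$. The sets $U_m$ are separated from each other and from the unit log-neighbourhood of $\supp\bar\omega$.
\item[(ii)] A vorticity bounded by $1$ and supported in $K_m$ induces $|\varphi|+[\varphi]\le e^{-L/10}$ near $\supp\bar\omega$. The same bound holds on $U_n$ for $t\notin[t^-,t^+]$ if $m\ne n$, and on $U_{n+1}$ for $t\in[t_{n+1}^+,t^-]$ if $m\ne n+1$.
\item[(iii)] Let $\bar\varphi=\varphi[\bar\omega]$. For $t\le t^-$ we have $[\bar\varphi]\le1$ on $U_n$. For $t\in[t^-,t^+]$ we have $|\bar\varphi-\bar\varphi(0)|+[\bar\varphi]\le e^{-L/10}$ on $U_n\cup U_{n+1}$. Finally $[\bar\varphi]\lessapprox R^{-2.18}$ on $U_n$ for $t\ge t^+$, and on $U_{n+1}$ for $t\in[t^+_{n+1},t^-]$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The position of $\bar\xi_m$ follows from \eqref{eq:ode} and Proposition~\ref{prop:pumps}(ii), (iii), because $\sum_{L_k<P}\lambda_k\le C\delta\Delta$. Different gates have values of $c$ at least $\Delta/2$ apart.

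In stage $k$, the gates $m<k$ and the pumps $m\le k$ are separated from all other gates by their values of $c$. It remains to compare the gates $m\ge k$ with the pumps $m>k$. By Proposition~\ref{prop:pumps}(iv), they are separated by $c$ before $t_k+C/M_k$ and after $t_k+\Delta_k/S_k$. In between, the gates have $q\ge Q_k/2$ and the pumps have $q\le-\lambda_k$.

(ii) We use Lemma~\ref{lem:far} and $\int_{K_m}x_1'x_2'\le Ce^{-4p_m}$. In each case $|x|+|x'|\ge e^{-p_m+Q/3-2\Delta}$. Indeed, either one of the gates involved has $q\ge Q/3-C\delta\Delta$, or $t\in[t_k^-,t_k^+]$ for some $k\le m$ and $\supp\bar\omega\subset\{c\le L_k+4\lambda_k\}$.

(iii) For $t\le t^-$, each source $x'$ either has $|\log(|x'|/|x|)|\ge\Delta/200$ or has $q'\le-\lambda$. Lemma~\ref{lem:far} gives the first bound. For $t\in[t^-,t^+]$ we have $|x|\le e^{-2Q/3}|x'|$.

For $t\ge t^+$ the sources have $c\le L+4\lambda$, while on $U_n$
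\[
c\ge p_n-Q_{n-1}-C\delta\Delta\ge L+1.09\Delta-C\delta\Delta .
\]
Hence $|x|\lessapprox R^{-1.09}|x'|$. The same computation applies to $U_{n+1}$.
\end{proof}

\section{Definition of the perturbations}\label{sec:pert}

Let $\bar X=\bar\xi_n(t^-)$. For $t\in[t^+_{n+1},t^-]$ the reference vorticity vanishes in $\{c>L_{n+1}+4\lambda_{n+1}\}$. Near the origin we can therefore expand
\begin{equation}\label{eq:taylor}
\bar\varphi=b_0(t)+b_1(t)(x_1^2-x_2^2)+\dots,\qquad b_1=\tO(e^{2L_{n+1}}).
\end{equation}
We set
\begin{equation}\label{eq:gamma}
\gamma=2\bar X_1^2\int_{t^+_{n+1}}^{t^-}b_1(t)\exp\Big(2\int_t^{t^-}b_0\Big)dt .
\end{equation}
By Proposition~\ref{prop:pumps}(iii), $\bar X_1\exp\int_t^{t^-}b_0\lessapprox e^{-L_{n+1}}R^{0.01}$. Hence $\gamma=\tO(R^{0.02})$.

Fix $\chi_0\in C_c^\infty((1,1.1))$ with $0\le\chi_0\le1$ and $\chi_0\not\equiv0$. Let $\chi(y)=\chi_0(y_1)\chi_0(y_2)$ if $\gamma\ge-1$, and $\chi(y)=\chi_0(y_1-1)\chi_0(y_2)$ otherwise. In both cases
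\begin{equation}\label{eq:nondeg}
|\gamma+2y_1^{-2}|\ge(1+|\gamma|)/5\qquad\text{near }\supp\chi .
\end{equation}
Let
\[
f^\circ(y)=\alpha\,\chi(y)\cos(y_1+Ny_2).
\]
We define $f_n$ to be the function that the reference flow transports, from time $0$ to time $t^-$, into $f^\circ(x_1/\bar X_1,x_2/\bar X_2)$. By Lemma~\ref{lem:sep}(iii), near $\xi_n$ this flow is a translation in $(a,b)$ up to $o(1)$ in $C^2$. So \eqref{eq:gate} holds, and all gates are defined by induction on $n$.

\subsection{Estimate on $\|\omega_0\|_{\BMO}$}
The supports of the functions $g_m$ and $f_m$ are pairwise disjoint and accumulate only at the origin. On them $|\log|x||\ge L_m/2$. This gives the smoothness, the pointwise bound and the convergence in $L^p$. The seeds and the gates tend to zero uniformly.

The bands of pump $m$ are supported in $\{x_2\le|x_1|\}$, so their gradient is at most $CM_m/(W_mx_2)$. Now any function $F$ on $\HH$ with $|\nabla F|\le\epsilon/x_2$ has $\|F\|_{\BMO}\le C\epsilon$. Indeed, on a square with top side at height $H$ we have $|F(x)-F(x_1,H)|\le\epsilon\log(H/x_2)$, whose mean is at most $\epsilon$. The oscillation of $F$ along the top side is also at most $\epsilon$.

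Since $M_m/W_m\to0$, the tails of the series tend to zero in $\BMO$. This proves Proposition~\ref{prop:iter}(i).

\subsection{Estimate on $\omega^J-\bar\omega$}
Fix $J\ge n$ and decompose the true solution as
\[
\omega^J=g+\sum_{p_m<P}f_m+j .
\]
Each summand is transported by the true flow. Here $g$ consists of the pumps with $L_m<P$, the remainder $j$ contains all deeper pumps and gates, and $f_m=0$ if $m>J$.

\begin{lemma}\label{lem:stab}
On $[0,t_{n-1}]$ the particles of the inner gates stay within log-distance $o(1)$ of their reference trajectories. The function $j$ is supported in $\{p\ge P\}$, and $|x||u[j]|=O(M)e^{-2P}$. The sets $U_n$ and $U_{n+1}$ are separated from $g$ and from the outer gates. On these sets, the function $\varphi=\varphi[g+\sum_{m<n}f_m]-\bar\varphi$ satisfies $|\varphi|+[\varphi]\le e^{-L/25}$.
\end{lemma}

\begin{proof}
Let $w=g-\bar g$ and $\Lambda(p)=e^{(p-P)/2000}$, so that $\Lambda\ge e^{-L/10}$ for $p\ge0$. For $m<n$, let $e^{-c_m(t)}$ be the distance from the origin of the reference trajectory from $\xi_m$. Let $\cD(t)\ge1$ be the least number such that, up to time $t$:
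\begin{itemize}
\item $|w|\le\cD\Lambda(p)$;
\item every particle of an outer gate $m$ is at Euclidean distance at most $\cD\Lambda(c_m)e^{-c_m}$ from its reference position.
\end{itemize}
We argue by continuity under three assumptions. First, $\cD\le e^{\Delta/4000}$. Second, $\supp j\subset\{p\ge P\}$. Third, true trajectories that start on $\supp\bar g$ at any time, or on an inner gate at time $0$, stay within log-distance $1$ of the reference ones. Then $w$ is supported within log-distance $1$ of $\supp\bar g$, and $|w|\le1$.

\emph{The remainder.} Let $A(t)$ be the maximum of $e^{-2P-2\Delta}$ and of $x_1x_2$ on $\supp j$. The gates in $j$, and the pumps with $L_m\le10P$, are bounded by $O(M)$, and Lemma~\ref{lem:thin}(ii) applies to them. Each other pump has area at most $e^{-L_m}$, so together they induce a velocity at most $C\sum M_me^{-L_m/2}\le A$. Thus $|x||u[j]|=O(M)A$.

At a particle with $x_1x_2=A$, this and Proposition~\ref{prop:pumps}(i) show that $j$ and $\bar g$ contribute $O(M)$ to $\dot p$. By Lemma~\ref{lem:smooth}(i), $w$ and the gates contribute $O(L)$. Hence $\log A$ grows by $O(L/M)=o(L)$, which improves the second assumption.

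\emph{The velocity difference.} Split $w$ into its part in $\{p'\le p\}$ and its parts in the layers $\{p+i<p'\le p+i+1\}$, $i\ge0$. Apply Lemma~\ref{lem:smooth}(i) to the first part and Lemma~\ref{lem:thin}(ii) to the others. Then do the same with $c$ in place of $p$. At points with $p\le P$ we obtain
\[
|V[w]|\le O(L)\cD\Lambda(p),\qquad|u[w]|\le O(L)\cD\Lambda(c)|x| .
\]
Next, apply the mean value theorem in $x'$ to the kernel of Lemma~\ref{lem:far}. At separated points, the displacement of outer gate $m$ changes $|\varphi|+[\varphi]$ by at most
\begin{equation}\label{eq:outer}
C\alpha_m^{1/2}\cD\Lambda(c_m)\min(1,e^{4(c-c_m)})\le C\alpha_m^{1/2}\cD\Lambda(c).
\end{equation}
The inner gates are controlled by Lemma~\ref{lem:sep}(ii), and $j$ by the previous step. Near $\supp\bar g$ we conclude that
\begin{equation}\label{eq:dV}
|V[\omega^J]-V[\bar\omega]|\le O(L)\cD\Lambda(p).
\end{equation}

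\emph{Gr\"onwall's inequality.} In the coordinates $(a,b)$,
\[
(\partial_t+V[\omega^J]\cdot\nabla)w=-(V[\omega^J]-V[\bar\omega])\cdot\nabla\bar g .
\]
Since $\|Z\bar g\|_0\le1$, and $p$ changes by $O(1)$ along the relevant trajectories, we get $|w|\le O(L)\Lambda(p)\int_0^t\cD$.

Consider now outer gate $m$, and set $d=\cD\Lambda(c_m)e^{-c_m}\ge e^{-2L}$. Its self-induced velocities in the two solutions, evaluated at corresponding particles, differ by at most $Cd\log(1/d)=O(L)d$. This is the usual estimate in the Lagrangian proof of Yudovich's theorem \cite[Section 2.3]{MP}. Near the gate, the rest of the reference velocity has Lipschitz constant $C|s|+O(M)$. The rest of the velocity difference is $O(L)d$, by the previous step. Also $|\dot c_m|\le|s|+O(M)$.

By Proposition~\ref{prop:pumps}(ii), all these rates have time integral $o(L)$. Hence $\cD\le e^{o(L)}$, which improves the first assumption.

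For the third assumption, note that the reference field has Lipschitz constant $O(M)$ in $(a,b)$ along the trajectories in question. The velocity difference there is at most $1$. Near $\supp\bar g$ this follows from \eqref{eq:dV} and $p\le P-\Delta$. On the inner gates we must add their own field, which is $O(L)\alpha$ by Lemma~\ref{lem:smooth}(i). So the log-distances are $o(1)$.

Finally, on $U_n\cup U_{n+1}$ we have $c\le1.2L$. Lemma~\ref{lem:far} applied to $w$, together with \eqref{eq:outer}, gives $|\varphi|+[\varphi]\le O(L^2)\cD\Lambda(c)\le e^{-L/25}$.
\end{proof}

\section{New signal}\label{sec:signal}

We now prove Proposition~\ref{prop:iter}(ii). We write $\rho=R^{-1.1}$. Up to factors $R^{C\delta}$, this is the ratio $e^{p_n-p_{n+1}}$ between the sizes of gates $n+1$ and $n$.

\subsection{Moving frames}
Let $m\in\{n,n+1\}$, $f=f_m$ and $\varphi_m=\varphi[\omega^J-f_m]$. Define $X=X^m(t)$ by
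\[
\dot X=\varphi_m(X)\,(-X_1,X_2),
\]
where $X(t_m^-)$ is the point $\bar X$ used in the definition of $f_m$. Set $y_i=x_i/X_i$. After rescaling space by the constant $\sqrt{X_1X_2}$, we have
\[
x=(e^{-\sigma}y_1,e^{\sigma}y_2),\qquad\dot\sigma=\varphi_m(X).
\]

Let $\phi$ be the function $\varphi_m-\dot\sigma$, cut off away from the box $K=\{y\in[\frac12,3]^2\}$. We cut off the contribution of $j$ inside $K_m$, and everything else inside $U_m$. The former is at most $e^{-100L}$ in all the norms below, by Lemma~\ref{lem:stab} and interior estimates for harmonic functions. Then $f$ is transported by
\[
v+u[f],\qquad v=\nabla^\perp\big(x_1x_2(\dot\sigma+\phi)\big).
\]
With $\eta=\sup(|\phi|+[\phi])$ we have $|\nabla v-{\rm diag}(-\dot\sigma,\dot\sigma)|\le C\eta$ everywhere. In the coordinates $y$ the field $v$ becomes $\nabla_y^\perp(y_1y_2\phi)$, which is at most $C\eta$ in $C^4(K)$. For gate $n$, Lemmas~\ref{lem:far}, \ref{lem:sep} and \ref{lem:stab} give
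\begin{equation}\label{eq:eta}
\eta\le C\ \text{ on }[0,t^-],\qquad
\eta\lessapprox\alpha\rho^4e^{-4|\sigma|}+e^{-L/25}\ \text{ on }[t^-,t^+],\qquad
\eta\lessapprox R^{-2.18}\ \text{ on }[t^+,t_{n-1}].
\end{equation}
The same lemmas give $\eta\le C$ for gate $n+1$.

It follows that $X^m$ stays within log-distance $o(1)$ of the reference trajectory, and that $f$ is supported well inside $K$. By Proposition~\ref{prop:pumps}, $\sigma$ differs from $-\min(Q_m,q_*)$ by a function of size and total variation at most $C\delta\Delta$. In particular $\sigma$ is monotone on each stroke, up to an error that $\lessapprox$ absorbs.

Set $E(f)=e^{|\sigma|}\|u[f]\|_{L^2}$. Testing against the stream function gives
\begin{equation}\label{eq:Hm1}
\|u[\partial_{y_1}F]\|_{L^2}\le e^{-\sigma}\|F\|_{L^2},\qquad
\|u[\partial_{y_2}F]\|_{L^2}\le e^{\sigma}\|F\|_{L^2},\qquad
E(f)\le C\|f\|_{L^2},
\end{equation}
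the last bound for any $f$ supported in $K$. By duality, $|\int f\ell\,dy|\le C\|\ell\|_{C^1(K)}E(f)$. The energy identity gives
\begin{equation}\label{eq:energy}
\frac d{dt}\|u[f]\|_{L^2}\le(|\dot\sigma|+C\eta)\|u[f]\|_{L^2}.
\end{equation}
By Lemma~\ref{lem:thin}(i), the self-induced velocity satisfies
\begin{equation}\label{eq:self}
|\dot y|\le C\alpha,\qquad\text{and}\qquad|\dot y_2|\le C\alpha e^{-2\sigma}\ \text{ if }\sigma\ge0 .
\end{equation}

We consider the moments $\mm_{ij}=\int f\ell\,dy$, with $\ell=y_1^iy_2^j$ and $ij\in\{11,13,31\}$. They obey
\begin{equation}\label{eq:mom}
\dot\mm_{ij}=\int f\,\nabla_y^\perp(y_1y_2\phi)\cdot\nabla_y\ell\,dy+\cB_{ij}[f],\qquad
\cB_{ij}[f]=\int f\,u[f]\cdot\nabla_x\ell\,dx .
\end{equation}
Cut off $\ell$ and integrate by parts. Then $\cB_{ij}$ becomes a quadratic form in $u[f]$ whose coefficients are entries of $\nabla_x^2\ell$. Hence
\begin{equation}\label{eq:B}
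\begin{gathered}
|\cB_{ij}[f]-\cB_{ij}[f']|\le C\big(E(f)+E(f')\big)E(f-f'),\\
|\cB_{11}[f]|+|\cB_{13}[f]|\le C\|u[f]\|_{L^2}^2\quad\text{if }\sigma\ge0 .
\end{gathered}
\end{equation}
For the second bound we cut off $x_1x_2$ and $e^{-2\sigma}x_1x_2^3$ radially, at $|x|\sim e^\sigma$.

We define the signal $z_m$ as the moment $\mm_{31}$ of gate $m$ at time $t_m^+$. Let $\ell_n$ be the function $x_1^3x_2/(\bar\xi_{n,1}^4\bar\xi_{n,2}^2)$ in the original variables, with $\bar\xi_n$ evaluated at time $t^+$, cut off inside $K_n(t^+)$. It does not depend on $J$, and \eqref{eq:test} holds. Set
\[
\eps_m=R_m^{-2.455},\qquad\eps_m'=R_m^{-2.401}.
\]
By downward induction on $n\le J$ we prove \eqref{eq:not}, together with
\begin{equation}\label{eq:ind}
|z_n|\le R^{-2.4},\qquad|\mm_{11}|+|\mm_{13}|\le R^{-4.68}\ \text{ at }t^+,\qquad E(f_n)\le R^{-2.34}\ \text{ on }[t^+,t_{n-1}].
\end{equation}
These bounds are trivial for the absent gate $J+1$. We assume them for gate $n+1$.

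One estimate for gate $n$ is immediate. An integration by parts shows that $f_n(0)=\partial_{y_2}F$ with $\|F\|_{L^2}\le C\alpha/N$. By \eqref{eq:Hm1}, \eqref{eq:energy} and the monotonicity of $\sigma$,
\begin{equation}\label{eq:fw}
\|u[f_n]\|_{L^2}\lessapprox\alpha e^\sigma/N\qquad\text{on }[0,t^*].
\end{equation}

\subsection{The incoming signal}
Let $t'\in(t^-,t^*)$ be the first time at which gate $n$ has $\sigma=\Delta$. Set $\kappa_i=X_i^{n+1}(t^-)/X_i^n(t^-)$. These numbers equal $\rho$ up to factors $R^{C\delta}$. We follow gate $n+1$, in its own frame, on $[t^+_{n+1},t']$. By \eqref{eq:ind} and \eqref{eq:energy} it has $E\lessapprox R^{-2.34}e^{2\sigma_+}$, so that $\cB_{ij}=\tO(R^{-4.68}e^{4\sigma_+})$.

On $[t^+_{n+1},t^-]$ we have $\eta\lessapprox R^{-2.18}$. Thus $\mm_{31}$ and $\mm_{13}$ change by $\tO(\alpha R^{-2.18})=\tO(R^{-3.38})$. For $\mm_{11}$ we need more precision. By \eqref{eq:taylor} and Lemmas~\ref{lem:sep} and \ref{lem:stab},
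\[
\nabla_y^\perp(y_1y_2\phi)\cdot\nabla_y(y_1y_2)=y_1y_2\,(y_1\partial_{y_1}-y_2\partial_{y_2})\phi
=2b_1(X_1^{n+1})^2y_1^3y_2+\tO(R^{-4.36}).
\]
Moreover $\dot\sigma=b_0+\tO(R^{-2.18})$. Inserting this in \eqref{eq:mom} and recalling \eqref{eq:gamma}, we find $\mm_{11}(t^-)=\gamma\kappa_1^2z_{n+1}+\tO(R^{-4.68})$.

On $[t^-,t']$ gate $n$ induces on $U_{n+1}$ a field $|\varphi|+[\varphi]\le CE(f_n)\lessapprox\alpha R^2/N$, by duality and \eqref{eq:fw}. The deeper gates induce $\tO(\alpha\rho^4)$. So the external field changes the moments by $\tO(\alpha^2\rho^4)$. The ratios $X_i^{n+1}/X_i^n$ change by factors $1+\tO(\alpha\rho^4)$.

We now pass to the frame of gate $n$, in which $\mm_{ij}$ is multiplied by $\kappa_1^{i+1}\kappa_2^{j+1}$. Set
\[
\mu=\kappa_1^4\kappa_2^2\,z_{n+1}.
\]
On $[t^-,t']$ the moments $\mm_{11},\mm_{31},\mm_{13}$ of gate $n+1$ are then $\gamma\mu$, $\mu$ and $0$, up to errors $\tO(R^{-9.08}e^{4\sigma_+})$. They determine the terms $k=1,2$ in \eqref{eq:G}, with coefficients that are at most $Ce^{-4|\sigma|}$ in $C^3(K)$.

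The terms $k\ge3$, and the gates $m\ge n+2$, contribute $\tO(\alpha\rho^8)=\tO(R^{-10})$. On $[t',t^*]$ the whole of $\eta$ is $\tO(R^{-9.6})$, by \eqref{eq:eta}. Therefore, on $[t^-,t^*]$ and in $C^3(K)$,
\begin{equation}\label{eq:H}
\begin{gathered}
y_1y_2\phi=\mu\big(H_\sigma(y)-y_1y_2H_\sigma(1,1)\big)+\tO(R^{-9.08}),\\
H_\sigma=\frac{4\gamma}\pi\,\frac{x_1x_2}{|x|^4}+\frac8\pi\,e^{-2\sigma}\,\frac{x_1x_2(x_1^2-x_2^2)}{|x|^8}.
\end{gathered}
\end{equation}
With $\theta=2\sigma+\log(y_2/y_1)$ we have $|x|^2=2y_1y_2\cosh\theta$ and $x_1^2-x_2^2=-2y_1y_2\sinh\theta$. This gives
\begin{equation}\label{eq:intH}
\int_\RR H_\sigma\,d\sigma=\frac\gamma{\pi y_1y_2}+\frac1{3\pi y_1^3y_2}.
\end{equation}

\subsection{The forward stroke}
From now on $f=f_n$. Let $\tilde f$ be the transport of $f_n(0)$ by $v$ alone. On $[0,t^-]$ the field $v$ agrees near the gate with the reference field, up to $Ce^{-L/25}$ in the coordinates $y$. Hence $\tilde f(t^-)$ is $f^\circ$ composed with a map that is $e^{-L/30}$-close to the identity in $C^2$.

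Let $\Psi(t)=\int_{t^-}^t(H_\sigma-y_1y_2H_\sigma(1,1))\,dt$. By \eqref{eq:H}, on $[t^-,t^*]$ we have
\begin{equation}\label{eq:passive}
\tilde f=\alpha\,{\rm Re}\big(\tilde\chi\,e^{i\Theta}e^{iNy_2}\big),\qquad
\tilde\chi=\chi+\tO(R^{-8}),\qquad
\Theta=y_1-N\mu\,\partial_1\Psi+\tO(R^{-0.05}),
\end{equation}
with errors measured in $C^2(K)$. The size of the tilt is
\[
\tau=N|\mu|(1+|\gamma|)/S .
\]
Since $N\rho^6=R^{2.43}$ and $\gamma=\tO(R^{0.02})$, we have $\tau\lessapprox R^{0.05}$ by \eqref{eq:ind}. Furthermore
\begin{equation}\label{eq:tau}
|z_{n+1}|\le\eps_{n+1}\ \Rightarrow\ \tau\lessapprox R^{-0.005},\qquad\quad
|z_{n+1}|\ge\eps'_{n+1}\ \Rightarrow\ \tau^{-1}\lessapprox R^{-0.029}.
\end{equation}
By Proposition~\ref{prop:pumps}(iii), $\dot\sigma=3S(1+o(1))$ on $[t^-,t']$. Hence $\|N\mu\Psi\|_{C^3}\le C\tau$, and \eqref{eq:intH} gives
\begin{equation}\label{eq:tilt}
\partial_1^2\Psi(t^*)=\frac2{3\pi Sy_1^3y_2}\Big(\gamma+\frac2{y_1^2}+o(1)(1+|\gamma|)\Big).
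\end{equation}

We next compare $f$ with $\tilde f$. Let $\Phi$ and $\tilde\Phi$ be the flows of $v+u[f]$ and of $v$. Then
\[
\frac d{dt}\|\Phi-\tilde\Phi\|_{L^2}\le(|\dot\sigma|+C\eta)\|\Phi-\tilde\Phi\|_{L^2}+\|u[f]\|_{L^2}.
\]
By \eqref{eq:fw}, $\|\Phi-\tilde\Phi\|_{L^2}\lessapprox\alpha e^\sigma/N$. So the $y_2$ components of the two flows differ by $\tO(\alpha/N)$ in $L^2$. On $K$ the $y_1$ components differ by at most $C\alpha$, by \eqref{eq:self}. Since $|\nabla(\tilde\chi e^{i\Theta})|\lessapprox R^{0.05}$, we obtain
\begin{equation}\label{eq:close}
\|f-\tilde f\|_{L^2}\lessapprox\alpha^2R^{0.05}=R^{-2.35}\qquad\text{on }[t^-,t^*].
\end{equation}
We write $f^*=\tilde f(t^*)=\alpha\,{\rm Re}(A^*e^{iNy_2})$, and regard it as a fixed function of $y$.

\subsection{The return stroke}
For $t\ge t^*$, let $Y$ and $A$ be the transports of $y_2$ and $A^*$ by the full field $v+u[f]$, starting at time $t^*$. By \eqref{eq:close}, $f=\alpha\,{\rm Re}(Ae^{iNY})+\tO(R^{-2.35})$ in $L^2$. Particles move by $\tO(\alpha)$ in $y$, by \eqref{eq:eta} and \eqref{eq:self}. So $A=A^*+\tO(\alpha R^{0.05})$.

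The standard logarithmic estimate for $\nabla u[f]$, together with the transport equation for $\nabla f$, gives $\|\nabla f\|_{L^\infty}\le e^{O(L)}$ and $\|\nabla u[f]\|_{L^\infty}=O(\alpha L)$. Along trajectories, $\zeta=e^\sigma\nabla_xY$ therefore satisfies
\[
\dot\zeta={\rm diag}(2\dot\sigma,0)\,\zeta+\tO(\alpha)|\zeta|,\qquad\zeta(t^*)=(0,1).
\]
Since $\sigma$ is now decreasing, it follows that $\partial_{y_2}Y=\zeta_2=1+\tO(\alpha)$. Consequently
\[
f=\partial_{y_2}\Big(\frac\alpha N\,{\rm Im}(A^*e^{iNY})\Big)+\tO(R^{-2.35})\qquad\text{in }L^2(K).
\]
By \eqref{eq:Hm1}, and by \eqref{eq:fw} for $t\le t^*$, we conclude that
\begin{equation}\label{eq:ret}
E(f)\lessapprox\alpha\min\big(1,e^{2\sigma_+}/N\big)+R^{-2.35}\qquad\text{on }[t^-,t_{n-1}].
\end{equation}

This proves the last bound in \eqref{eq:ind}. For the other two, note that the moments are $\tO(\alpha/N)$ at time $t^-$. On $[t^-,t^+]$ the external field changes them by $\tO(\alpha^2\rho^4)$. By \eqref{eq:B} and \eqref{eq:ret},
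\[
|\cB_{11}|+|\cB_{13}|\lessapprox\alpha^2/N+R^{-4.7},\qquad|\cB_{31}|\le C\alpha^2 .
\]
Since $t^+=o(1)$, this proves \eqref{eq:ind}.

\subsection{The quadratic term}
Let $I$ be the set of times in $[t^-,t^+]$ at which $e^{2\sigma}\ge N\alpha^{1/2}$. Outside $I$ we have $E(f)\lessapprox\alpha^{3/2}$, by \eqref{eq:ret}. Between a time in $I$ and $t^*$, particles move by $\tO(\alpha^{1/2}/N)$ in $y_2$ and by $C\alpha$ in $y_1$, by \eqref{eq:eta} and \eqref{eq:self}. With \eqref{eq:close}, this gives $\|f-f^*\|_{L^2}\lessapprox\alpha^{3/2}$ on $I$. From \eqref{eq:mom} and \eqref{eq:B} we deduce
\begin{equation}\label{eq:z}
z_n=\int_I\cB_{31}[f^*]\,dt+\tO(R^{-3}).
\end{equation}

\emph{The case $|z_{n+1}|\ge\eps_{n+1}'$.} By \eqref{eq:nondeg}, \eqref{eq:passive} and \eqref{eq:tilt}, on the support of $f^*$ we have $|\partial_1\Theta|\ge\tau/C$ and $|\partial_1^2\Theta|\le C\tau$. An integration by parts gives $f^*=\partial_{y_1}F$ with $\|F\|_{L^2}\le C\alpha/\tau$. So $E(f^*)\le C\alpha/\tau$ on $I$. By \eqref{eq:B}, \eqref{eq:tau} and \eqref{eq:z},
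\[
z_n=\tO(\alpha^2\tau^{-2}+R^{-3})=\tO(R^{-2.458}).
\]
Hence $|z_n|\le\eps_n$.

\emph{The case $|z_{n+1}|\le\eps_{n+1}$.} Now $\|f^*-f^\circ\|_{L^2}\lessapprox\alpha R^{-0.005}$. We may therefore replace $f^*$ by $f^\circ$ in \eqref{eq:z}, at the cost of $\tO(R^{-2.405})$. Set
\[
\nu=Ne^{-2\sigma},\qquad
k_\nu(r,r')=\tfrac12\big(e^{-\nu|r-r'|}-e^{-\nu(r+r')}\big)>0,\qquad
B(y)=\int_0^\infty k_\nu(y_1,r')\chi(r',y_2)e^{ir'}dr' .
\]
Then $(\nu^2-\partial_1^2)B=\nu\chi e^{iy_1}$, and $B$ vanishes at $y_1=0$. The function $B$ and its first two derivatives in $y_2$ are bounded by $C\min(\nu,\nu^{-1})e^{-\nu(y_1-3)_+}$.

Let $\psi^\circ=\alpha N^{-1}{\rm Re}(Be^{iNy_2})$. Since $\Delta_x=e^{2\sigma}\partial_{y_1}^2+e^{-2\sigma}\partial_{y_2}^2$, we find
\[
\|y_1(\Delta_x\psi^\circ+f^\circ)\|_{L^2}\le C\alpha/N .
\]
By Hardy's inequality, $e^\sigma\|u[f^\circ]-\nabla^\perp\psi^\circ\|_{L^2}\le C\alpha/N$. We insert $\psi^\circ$ in $\cB_{31}$ and integrate by parts the terms that contain $e^{\pm2iNy_2}$. Up to an error at most $C\alpha^2/N$,
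\begin{align*}
\cB_{31}[f^\circ]&=\frac{3\alpha^2}2\int y_1^2y_2\,{\rm Im}\big(B\chi e^{-iy_1}\big)\,dy\\
&=-\frac{3\alpha^2}4\iiint(r^2-r'^2)\sin(r-r')\,k_\nu(r,r')\,\chi(r,y_2)\chi(r',y_2)\,y_2\,dr\,dr'\,dy_2 .
\end{align*}
The integrand is nonnegative, because $|r-r'|\le0.1$ on its support. For $\nu\in[1,2]$ the integral is at least $1/C$. This range of $\nu$ is crossed within $I$, near $\sigma=4.515\Delta$, and the crossing lasts at least $1/(CS)$. Thus
\[
|z_n|\ge\frac{\alpha^2}{CS}-R^{-2.405+C\delta}\ge R^{-2.401}=\eps_n' .
\]
This proves \eqref{eq:not} and completes the proof of Proposition~\ref{prop:iter}.\qed

\end{document}
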